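\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Easy}{Easy}
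\DeclareMathOperator{\Hard}{Hard}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Scaling limit of the GFF network]{Scaling limit of the network and the random walk driven by the two-dimensional Gaussian free field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give each edge $(u,v)$ of $\Z^2$ the conductance $\e^{\gamma(\eta_u+\eta_v)}$, where $\eta$ is the discrete Gaussian free field. We prove that, for every $\gamma>0$, the effective conductances between macroscopic sets converge after division by a deterministic slowly varying factor. The limit is described by an energy form which is a local, similarity-invariant function of the continuum free field. The voltages converge as well, and so does the path of the associated random walk modulo time parametrization. In the whole high-temperature phase $\gamma<\sqrt{\pi/2}$, the walk run in its own time converges to a diffusion that is reversible for the Liouville measure. Scaling limits for models of this type were previously known only at weak disorder.
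\end{abstract}
\maketitle

\section{Introduction}

Consider the discrete Gaussian free field (GFF) $\eta$ on $\Z^2$ with $\eta_0=0$. Its covariance is the Green function of simple random walk killed at the origin. Given $\gamma>0$, we make $\Z^2$ an electric network by setting
\[
c_{uv}:=\e^{\gamma(\eta_u+\eta_v)}\quad(u\sim v),\qquad \pi(u):=\sum_{v\sim u}c_{uv}.
\]
Let $X$ be the walk that jumps from $u$ to $v$ with probability $c_{uv}/\pi(u)$, and let $P^u$ be its law, given $\eta$, when $X_0=u$. Biskup, Ding and Goswami \cite{BDG} showed that resistances at distance $N$ are of order $N^{o(1)}$, and deduced the exponents of the return probability and of the mean exit time. The final goal they set was a scaling limit for the resistances, the voltages and the walk. Here we construct such limits without assuming that $\gamma$ is small.

We write $|\cdot|$ for the $\ell^\infty$-norm on $\R^2$, $B(x,r)$ for its closed balls, and $\beta:=2\gamma$. For real $N\ge1$ let $h_N(x):=\eta_{Nx}-\text{const}$ on $N^{-1}\Z^2$. We extend $h_N$ to be constant on the squares centered at the lattice points, and choose the constant so that $h_N$ has mean zero on $B(0,1)$. Then $h_N$ converges in law in $H^{-1/4}_{\rm loc}(\R^2)$ to a whole-plane GFF $h$. Let $\cC$ be the space of continuous functions on $\R^2$ that are constant outside a compact set, with the supremum norm. The rescaled network is encoded by
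\begin{equation}\label{e:EN}
\cE_N(f):=\frac1{a_N}\sum_{\text{edges }(x,y)\text{ of }N^{-1}\Z^2}\e^{\gamma(h_N(x)+h_N(y))}\bigl(f(x)-f(y)\bigr)^2,\qquad f\in\cC,
\end{equation}
where $\log a_N$ is the expected logarithm of the effective conductance between $\{|u|\le N\}$ and $\{|u|\ge2N\}$ in the original network.

A \emph{condenser} $\bA=(A_0,A_1)$ is a pair of disjoint nonempty sets, each a finite union of closed, nondegenerate, possibly unbounded rectangles, whose \emph{gap} $\R^2\setminus(A_0\cup A_1)$ is bounded. All rectangles are axis-parallel. For a form $\cE$ on $\cC$ put
\[
\cp_\cE(\bA):=\inf\{\cE(f)\colon f=0\text{ on }A_0,\ f=1\text{ on }A_1\},
\]
and call the minimizer the \emph{voltage}. Thus $\cp_{\cE_N}(\bA)$ is the normalized effective conductance between $A_0$ and $A_1$, the reciprocal of the effective resistance. Lattice voltages are interpolated bilinearly.

The limit will be an \emph{energy form}: a densely defined, lower semicontinuous, Markovian and strongly local quadratic form on $\cC$, with energy measures $\mu_f$ (Definition~\ref{d:form}).

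\begin{theorem}\label{t:network}
For every $\gamma>0$ the function $N\mapsto a_N$ is slowly varying, and there is an energy form $\cE_h$, measurable with respect to $h$, such that the following holds. For any finite family of condensers, $h_N$ and the capacities and voltages for $\cE_N$ converge jointly in law, as $N\to\infty$, to $h$ and the capacities and voltages for $\cE_h$. The limiting capacities lie in $(0,\infty)$, and the voltages converge in the uniform topology. Moreover, with the convention $\cE_{h+t}=\e^{\beta t}\cE_h$ for $t\in\R$:
\begin{enumerate}
\item[(i)] for open $U$, the restriction of $\cE_h$ to functions with compact support in $U$ is determined by $h|_U$;
\item[(ii)] for smooth $\varphi\in\cC$, a.s.\ $\cE_{h+\varphi}$ has the same domain as $\cE_h$ and has energy measures $\e^{\beta\varphi}\mu_f$;
\item[(iii)] for each similarity $\Phi$ of the plane, a.s.\ $\cE_{h\circ\Phi}(f\circ\Phi)=\cE_h(f)$ for all $f\in\cC$.
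\end{enumerate}
\end{theorem}

The form $\cE_h$ determines where the walk goes. In the next statement, curves are taken modulo increasing reparametrization, with the uniform distance minimized over parametrizations.

\begin{theorem}\label{t:path}
Let $\gamma>0$, let $U$ be a bounded open rectangle, and let $x_N\in N^{-1}\Z^2$ tend to $x\in U$. The law under $P^{Nx_N}$ of the curve traced by $X/N$ until it leaves $U$ converges in distribution, jointly with $h_N$, to a law on curves that is determined by $\cE_h$.
\end{theorem}

The time that the walk needs is governed by $\pi$, which has a freezing transition at $\gamma_{\rm c}:=\sqrt{\pi/2}$. Below $\gamma_{\rm c}$ we obtain a full invariance principle. Put
\[
\psi:=2+2(\gamma/\gamma_{\rm c})^2,\qquad T_N:=N^\psi/a_N,
\]
and let $\mathbf P_N^x$ be the law under $P^{Nx}$ of the linearly interpolated path $t\mapsto X_{tT_N}/N$.

\begin{theorem}\label{t:walk}
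Let $0<\gamma<\gamma_{\rm c}$. There are laws $(\mathbf P^x_h)_{x\in\R^2}$ on $C([0,\infty),\R^2)$, determined by $h$, such that
\[
(h_N,\mathbf P_N^{x_N})\ \overset{\rm law}\longrightarrow\ (h,\mathbf P_h^x)\qquad\text{whenever }x_N\to x.
\]
Almost surely these laws are weakly continuous in $x$ and define a strong Markov process which leaves every bounded set and is reversible for the Liouville measure $\lim_{\epsilon\downarrow0}\epsilon^{\psi-2}\e^{\beta h_\epsilon(x)}\,dx$, where $h_\epsilon$ denotes the circle average.
\end{theorem}

In particular, for $\gamma<\gamma_{\rm c}$ we have $\max_{t\le T}|X_t|\le T^{1/\psi+o(1)}$ in probability. This matches the lower bound in \cite[Theorem 1.3]{BDG} and the prediction of \cite{CL}.

\subsection{Background and earlier results}
The questions treated here are raised in \cite[Section 1.3]{BDG} and developed in \cite[Lecture 16]{Bi}. Two papers come closest to ours. Ding and Wang \cite{DW} proved tightness of the resistances and of the walk for sufficiently small $\gamma$, with a smoothed field in place of $\eta$. Armstrong, Bou-Rabee and Kuusi \cite{ABK} proved that a Brownian particle in a log-correlated potential on $\R^d$, $d\ge2$, has a unique scaling limit when the disorder is sufficiently weak. Their renormalization argument shows that the operator stays close to a multiple of the Laplacian at every scale. That closeness is unavailable for general $\gamma$. We use planarity instead, so our method says nothing about $d\ge3$.

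Proving uniqueness by showing that two optimal comparison constants coincide is the scheme of Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} for Sierpi\'nski carpets and of Gwynne and Miller \cite{GM} for the Liouville quantum gravity metric; see also \cite{DG}. It was adapted to energy forms in a log-correlated potential in \cite{ABK}. Related results for resistance forms on loop ensemble gaskets and critical percolation are in \cite{MY,DMMY}. We follow this scheme, with a different argument for its decisive step.

The process in Theorem~\ref{t:walk} has the same reversible measure as Liouville Brownian motion \cite{GRV,Be}. The latter is a time change of Brownian motion, whereas here, by Theorem~\ref{t:network}(ii), the field also acts on the energy.

\subsection{Outline of the argument}
The first task is to control conductances up to constant factors (Section~\ref{s:RSW}). Suppose that the easy and hard crossing conductances of a rectangle typically differ by a factor at most $\e^L$. Widman's hole-filling technique \cite{Wi} shows that the energy of a voltage is spread out after $\e^{CL}$ dyadic scales. By hypercontractivity and averaging over translations, as in \cite{Ta,BKS,Ch}, the $k$-th scale contributes only about $1/k$ to the variance of a log-conductance. Fluctuations are therefore of order $\sqrt L$. A Russo--Seymour--Welsh (RSW) argument, based on the tortuosity idea of Bollob\'as and Riordan \cite{BR}, then gives $L\le C\sqrt L\log L$. So $L$ is bounded, whatever the size of $C=C(\gamma)$.

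In Section~\ref{s:limits} we extract subsequential limits of $\cE_N$ and show that they are local functions of $h$. Section~\ref{s:unique} proves that two limits $\cE,\cE'$ coincide. They are comparable, so there is a largest $c_*$ for which $D:=\cE'-c_*\cE$ is nonnegative. The kernel of such a difference is unchanged when a smooth function is added to $h$. Its uniform closure is therefore deterministic, and by symmetry it contains either only constants or all functions. Compactness turns this into a quantitative alternative at each scale, and both cases improve one of the optimal constants. The walk is treated in Section~\ref{s:walk}.

\subsection{Remaining questions}
For $\gamma\ge\gamma_{\rm c}$ we identify the limiting path but not its time parametrization, which should involve the critical or the atomic chaos measure. We do not show that $a_N$ converges. It is also natural to expect that Theorem~\ref{t:network}(iii) extends to conformal maps.

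Throughout, $c$ and $C$ denote positive constants that may depend on $\gamma$. To \emph{clamp} a function to $[a,b]$ is to replace it by $a\vee(f\wedge b)$.

\section{Estimates for planar networks}\label{s:det}

In this section the conductances on $\Z^2$ are arbitrary positive numbers, and paths are self-avoiding. On a given subnetwork we write
\[
\mu_{f,g}(\{y\}):=\tfrac12\sum_{z\sim y}c_{yz}(f_y-f_z)(g_y-g_z),\qquad \mu_f:=\mu_{f,f},
\]
and we let $\cE(f,g)$ and $\cE(f)$ be the total masses. Expanding edge by edge gives
\begin{equation}\label{e:picone}
\cE(\chi w)=\cE(w,\chi^2w)+\sum_{\text{edges }(y,z)}c_{yz}w_yw_z(\chi_y-\chi_z)^2 .
\end{equation}

\subsection{Moduli, cells and bricks}
The modulus $\Mod\Gamma$ of a family of paths is the infimum of $\sum_ec_e\rho_e^2$ over edge lengths $\rho\ge0$ that give every path of $\Gamma$ length at least one. The modulus of the paths joining two sets is the effective conductance between them \cite{Du}. We use three standard consequences of the definition.
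\begin{enumerate}
\item[(M1)] If every path of $\Gamma$ contains a path of $\bigcup_i\Gamma_i$, then $\Mod\Gamma\le\sum_i\Mod\Gamma_i$.
\item[(M2)] For any $\rho\ge0$, some path of $\Gamma$ has length at most $(\sum_ec_e\rho_e^2/\Mod\Gamma)^{1/2}$, where the sum is over the edges used by $\Gamma$.
\item[(M3)] If $\bigcup_iP_i$ contains a path of $\Gamma$ for every choice of $P_i\in\Gamma_i$, then $(\Mod\Gamma)^{-1/2}\le\sum_i(\Mod\Gamma_i)^{-1/2}$.
\end{enumerate}

A \emph{cell} of side $r\in2^{\Z}$ is a square $q=r(z+[0,1]^2)$ with $z\in\Z^2$. On the lattice we only use $r\ge1$. We write $tq$ for the concentric dilate of $q$. For $x\in\R^2$ let $q_r(x):=r(\lfloor x/r\rfloor+[0,1]^2)$ and $S_j=S_j(x,r):=(2j+1)q_r(x)$, so that $B(x,jr)\subset S_j\subset B(x,(j+1)r)$. The cells of $S_j$ not in $S_{j-1}$ form the $j$-th \emph{ring}. Rings $4$ through $8$ form the \emph{collar} of $x$ at scale $r$.

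The \emph{bricks} of $q$ are the three rows and the three columns of cells in $3q$. An \emph{easy} crossing of a brick joins its long sides inside the brick, and a \emph{hard} crossing joins its short sides. Let $\Easy(q)$ be the largest easy conductance and $\Hard(q)$ the smallest hard conductance among the bricks of $q$. For $K\ge2$, call $q$ \emph{$K$-good} if $\Easy(q)\le K\Hard(q)$. Cells are adjacent if they share a side.
\begin{enumerate}
\item[(B1)] A path from $q$ to $\partial(3q)$ contains an easy crossing of a brick of $q$.
\item[(B2)] For each cell in a connected family, choose hard crossings of its middle row and middle column. Their union is connected. For the $j$-th ring it contains a circuit in $S_{j+1}$ surrounding the interior of $S_{j-2}$. For a straight row of cells it contains a lengthwise crossing of the row.
\item[(B3)] Adjacent cells $q,q'$ share a brick, and a hard crossing of it contains an easy crossing of a perpendicular brick of $q'$. Hence $\Hard(q)\le\Easy(q')$. On a connected family of $n$ cells that are $K$-good we thus have $\max\Easy\le K^n\min\Hard$.
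\end{enumerate}

A \emph{two-terminal problem of resolution $s$} is a subnetwork $\Omega$ with disjoint nonempty terminals $A_0,A_1$ of one of two kinds. In the first, $\Omega$ is a lattice rectangle with sides at least $s$ and the terminals are two opposite sides. In the second, $\Omega=\Z^2$, the terminals are at distance at least $s$, all their components have diameter at least $s$, and one terminal has finite complement. The problem has \emph{size $N$ and shape $\Lambda$} if $s\ge N/\Lambda$ and the rectangle, or that finite complement, lies in $B(0,\Lambda N)$. Using (B1) and (M1) for the upper bound, (B2) and (M3) for the lower bound, and then (B3), we get:
\begin{enumerate}
\item[(B4)] If $r\le N/(64\Lambda)$ and all cells of side $r$ in $B(0,2\Lambda N)$ are $K$-good, then the conductances of any two problems of size $N$ and shape $\Lambda$ differ by a factor at most $K^C$, where $C$ depends only on $\Lambda$ and $N/r$.
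\end{enumerate}

\subsection{Hole filling and a Harnack inequality}

\begin{lemma}\label{l:hole}
There is an absolute constant $C_0\ge1$ with the following property. Suppose that all cells in the collar of $x$ at scale $r$ are $K$-good, and put $M:=K^{C_0}$.
\begin{enumerate}
\item[(a)] The voltage $u$ of any two-terminal problem of resolution $40r$ obeys
\[
\mu_u(B(x,r))\le(1-1/M)\,\mu_u(B(x,16r)).
\]
\item[(b)] If $v$ is nonnegative on $B(x,16r)$ and superharmonic on $B(x,10r)$, then $B(x,10r)$ contains a circuit surrounding $B(x,r)$ on which $\max v\le\e^M\min v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ and $H$ be the maximum of $\Easy$ and the minimum of $\Hard$ over the collar, so that $E\le K^{240}H$. For $j\in\{4,8\}$, (B1) and (M1) give a function $\chi_j$ with $\cE(\chi_j)\le CE$ that equals $1$ on $S_j$ and vanishes off the interior of $S_{j+1}$.

(a) Let $\rho:=|\nabla u|$ on the edges of $\Omega$ and $\rho:=0$ elsewhere. By (B2) and (M2) there is a circuit in $S_9$ surrounding the interior of $S_6$, with $\rho$-length at most
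\[
\ell:=C\bigl(\mu_u(B(x,16r)\setminus B(x,r))/H\bigr)^{1/2}.
\]
We may assume that $\Omega$ meets $B(x,r)$. View $\Omega$ as a filled region. The sets $\Omega\cap S_5$ and $\Omega\setminus S_9$ are connected, and the circuit separates them. Since $\Omega$ is simply connected, a single component $\sigma$ of the part of the circuit in $\Omega$ already separates them. The oscillation of $u$ on $\sigma$ is at most $\ell$. A terminal that meets the inner side of $\sigma$ also meets $\sigma$, because its components do not fit in $S_9$. By the maximum principle, the oscillation of $u$ on $\Omega\cap S_5$ is at most $\ell$.

At most one terminal meets $S_5$. Let $t$ be the value of $u$ on it, or any value of $u$ on $\Omega\cap S_5$ if there is none, and put $w:=u-t$. Then $\chi_4^2w$ vanishes on both terminals, so $\cE(w,\chi_4^2w)=0$. Now \eqref{e:picone} gives
\[
\mu_u(B(x,r))\le\cE(\chi_4w)\le CE\ell^2\le CK^{240}\mu_u(B(x,16r)\setminus B(x,r)),
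\]
which rearranges to the claim.

(b) By adding a small constant we may assume $v>0$. Apply \eqref{e:picone} with $w=v$ and $\chi=\chi_8/v$. The first term on the right is nonnegative, so
\[
CE\ge\sum_{(y,z)\subset S_8}c_{yz}\frac{(v_y-v_z)^2}{v_yv_z}\ge\sum_{(y,z)\subset S_8}c_{yz}(\log v_y-\log v_z)^2 .
\]
By (B2) and (M2) for the fourth ring, $\log v$ varies by at most $C(E/H)^{1/2}$ on a suitable circuit.
\end{proof}

\subsection{Paths without hooks}
Let $d$ and $N$ be powers of two with $1\le d\le N/1024$, and put $\cW:=2d\Z\cap[N/8,N/2]$. A \emph{grid line} is a horizontal or vertical line through $d\Z^2$. For $w\in\cW$ let
\[
R_w:=[0,w]\times[-w/2-5d,\,w/2+5d].
\]
Let $\Gamma_w$ be the family of paths in $R_w$ that end on the top side and start either on the bottom side or on the lower half of the left side. A \emph{hook family} is an image of some $\Gamma_w$ under a symmetry of $d\Z^2$. Its members, in either orientation, are \emph{hooks}. By planarity,
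\begin{equation}\label{e:hookglue}
\begin{gathered}
\text{the union of a path in $\Gamma_w$ and a path in the reflection of $\Gamma_w$}\\
\text{in the horizontal axis contains a top-bottom crossing of $R_w$.}
\end{gathered}
\end{equation}
The next lemma is a quantitative, deterministic form of an argument in \cite{BR}.

\begin{lemma}\label{l:crooked}
A path of diameter at least $N/2$ that contains no hook has $2^{\lfloor N/(212d)\rfloor}$ edge-disjoint subpaths of diameter at least $N/4$.
\end{lemma}

\begin{proof}
Consider a subpath that stays between two parallel grid lines at distance $w\in\cW$. We make two observations about it.
\begin{enumerate}
\item Its extent along the lines is less than $w+11d$. Otherwise it would cross a copy of $R_w$ lengthwise.
\item If it starts on one of the lines, then its displacement along the lines stays below $w/2+6d$.
\end{enumerate}
To check (2), suppose that the lines are vertical and that the subpath climbs by $w/2+6d$. Place a copy of $R_w$ between the lines, with its midline at the first grid height at or above the starting point. Stop the subpath when it reaches the top. If it has touched the bottom, keep only the part after the last such visit. What remains is a hook.

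It suffices to show that a subpath of diameter at least $s\in[N/4,N/2]$ contains two edge-disjoint subpaths of diameter at least $s-53d$. Say the diameter is attained horizontally. Then some subpath $P$ joins two vertical grid lines at a distance $w\in\cW\cap(s-3d,s]$ and stays between them. By (1), applied to horizontal lines at distance $w-12d$, the vertical extent of $P$ exceeds $w-13d$. By (2), the lowest point of $P$ is less than $w/2+6d$ below either endpoint. So the highest point is more than $w/2-19d$ above either endpoint.

Cut $P$ at a highest point. Read from the endpoint of $P$, each piece starts on a grid line, stays on one side of it, and climbs by more than $(w-50d)/2+6d$. By (2), its horizontal extent exceeds $w-50d\ge s-53d$.
\end{proof}

\section{Gaussian preliminaries}\label{s:gauss}

\subsection{Conventions and standard inequalities}
From now on we add to $h_N$ and $h$ an independent centered Gaussian constant $Z$. This multiplies all conductances by $\e^{\beta Z}$ and does not affect the walk, so it suffices to prove the theorems for the modified fields. The Cameron--Martin space of $h$ then contains the smooth functions in $\cC$ as a dense subspace. We write $h(q)$ for the mean of $h$ over $q$, and similarly for the lattice fields.

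The potential kernel satisfies $\mathfrak a(z)=\frac12\Var(\eta_z)=\frac2\pi\log\|z\|_2+c_0+O(|z|^{-2})$, see \cite{LL}. Hence, on bounded sets,
\begin{equation}\label{e:cov}
\Cov(h_N(x),h_N(y))=-\tfrac2\pi\log\bigl(|x-y|\vee N^{-1}\bigr)+O(1).
\end{equation}
We fix $\Var Z$ so large that these covariances are nonnegative on $B(0,2)$. The FKG inequality \cite{Pitt} then holds there. Modulo constants, the law of $h_N$ is invariant under all symmetries of the lattice. A bounded translation changes the additive constant by a centered Gaussian of bounded variance.

Let $F$ be a Lipschitz function of a Gaussian vector with covariance $\Sigma$, and let $(\mathsf P_t)$ be the Ornstein--Uhlenbeck semigroup. We use the following facts, see \cite{Ch,Pis}:
\begin{gather}
\Var F=\int_0^\infty\e^{-t}\,\E\langle\nabla F,\Sigma\,\mathsf P_t\nabla F\rangle\,dt\le\E\langle\nabla F,\Sigma\nabla F\rangle,\label{e:var}\\
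\E\,\e^{t(F-\E F)}\le\E\exp\bigl(2t^2\langle\nabla F,\Sigma\nabla F\rangle\bigr),\label{e:pisier}\\
\E[W\,\mathsf P_tW]\le\|W\|_{1+\e^{-t}}^2\le(\E W)^{1+\tanh(t/2)}\qquad\text{if }0\le W\le1.\label{e:hyper}
\end{gather}

\subsection{Most scales are good}
The next two lemmas hold both for $\eta$ and for $h$.

\begin{lemma}\label{l:decouple}
There is $p<\infty$ such that $\P(\bigcap_iG_i)\le\prod_i\P(G_i)^{1/p}$ whenever $Q_1,\dots,Q_m$ are disjoint squares and each event $G_i$ is determined by the field in $Q_i$ modulo constants.
\end{lemma}

\begin{proof}
By \cite[Theorem 1(i)]{CDP}, centered jointly Gaussian vectors $Y_i$ satisfy $\E\prod f_i(Y_i)\le\prod\|f_i(Y_i)\|_p$ for $f_i\ge0$ if their joint covariance matrix is at most $p$ times its block-diagonal part. After finite-dimensional approximation it is thus enough to show that
\[
\Bigl\|\sum_i\rho_i\Bigr\|_*^2\le p\sum_i\|\rho_i\|_*^2
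\]
for test functions $\rho_i$ of mean zero supported in $Q_i$. Here $\|\rho\|_*:=\sup\{(\varphi,\rho)\colon\|\nabla\varphi\|_2\le1\}$ is proportional to the standard deviation of the field tested against $\rho$.

Given $\varphi$, subtract its mean on $Q_i$, reflect in the sides of $Q_i$ and multiply by a cutoff. By the Poincar\'e inequality the resulting function $\varphi_i$ obeys $\|\nabla\varphi_i\|_2^2\le p\|\nabla\varphi\|_{L^2(Q_i)}^2$ for an absolute $p$. Since $(\varphi,\rho_i)=(\varphi_i,\rho_i)\le\|\nabla\varphi_i\|_2\|\rho_i\|_*$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Put $I_n:=\{2^{-k}\colon n<k\le2n\}$. Given events $G_q$ indexed by cells, we call a scale \emph{good for $x$} if $G_q$ occurs for all $q$ in the collar of $x$ at that scale.

\begin{lemma}\label{l:scales}
For each $\zeta\ge1$ there is $\epsilon(\zeta)>0$ such that the following holds. Let $N$ be a power of two and let $J\subset NI_n$ have at least $n/2$ elements. For each cell $q$ with side in $J$, let $G_q$ be an event of probability at least $1-\epsilon(\zeta)$ that is determined by the field in $5q$ modulo constants. Then, for $\Lambda\ge1$, with probability at least $1-C\Lambda^22^{-\zeta n}$, at least $\frac9{10}|J|$ scales of $J$ are good for each $x\in B(0,\Lambda N)$.
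\end{lemma}

\begin{proof}
If the conclusion fails at $x$, then there are $m:=\lceil n/80\rceil$ scales that are not good for $x$ and whose ratios are powers of $16$. For $q$ in the collar at scale $r$ we have $5q\subset\{r\le|\cdot-x|\le11r\}$, so Lemma~\ref{l:decouple} applies to one failing cell from each of these scales. The probability of failure at $x$ is thus at most $2^n(240\,\epsilon^{1/p})^m$. All the collars are determined by $q_{4^{-n}N}(x)$, which takes at most $C\Lambda^216^n$ values. Now take $\epsilon$ small.
\end{proof}

When $J=NI_n$, the conclusion provides at least $n/5$ good scales whose ratios are powers of $16$. We call such scales \emph{separated}.

\subsection{Limits that are functions of the field}
\begin{lemma}\label{l:contig}
Suppose that $(h_N,Y_N(h_N))\to(h,Y(h))$ in law along a sequence, where $Y_N$ and $Y$ are measurable and real-valued. If $g_N\to g$ in law and the laws of $g_N$ are contiguous to those of $h_N$, then $(g_N,Y_N(g_N))\to(g,Y(g))$ in law.
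\end{lemma}

\begin{proof}
Choose continuous functions $Y^k$ with $Y^k(h)\to Y(h)$ in probability. Then $Y_N(h_N)-Y^k(h_N)$ tends to zero in probability as $N\to\infty$ and then $k\to\infty$. By contiguity the same holds for $g_N$. Contiguity also makes the law of $g$ absolutely continuous with respect to that of $h$, so $Y^k(g)\to Y(g)$ in probability.
\end{proof}

The lemma applies to $h_N+\varphi$ for smooth $\varphi\in\cC$, since the discrete Cameron--Martin norm of $\varphi$ is bounded. It also applies to bounded lattice translates of $h_N$, and to $h_{N/r}(r\,\cdot)$ for fixed $r>0$. Indeed, the gradients of these fields have the same law as those of $h_N$, and given the gradients their mean on $B(0,1)$ is $Z$ plus a tight shift.

\section{An RSW theorem with bounded loss}\label{s:RSW}

Until Section~\ref{ss:reg} we work on $\Z^2$, with the conductances defined by the field $h_N(\cdot/N)$. Our aim is:

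\begin{proposition}\label{p:moments}
For each $\Lambda\ge2$ and $t\in\R$, the conductance $\Con$ of a two-terminal problem of size $N$ and shape $\Lambda$ obeys $\E(\Con/a_N)^t\le C(\Lambda,t)$. Moreover, $a_{N'}/a_N$ is bounded above and below when $N'/N$ is, and $|\log a_N|\le C\sqrt{\log 2N}$.
\end{proposition}

\subsection{Concentration from hole filling}
Let $N$ be a power of two. For a two-terminal problem with voltage $u$, let $\nu:=\mu_u/\Con$, a probability measure on the vertices. It does not depend on the additive constant of the field. The variational formula for $\Con$ shows that the gradient of $\log\Con$ with respect to the field is $\beta\nu$. Let $\mathcal Q_k$ be the set of cells of side $2^{-k}N\ge1$. By \eqref{e:cov}, on $B(0,2\Lambda N)$,
\begin{equation}\label{e:covcells}
\Sigma(y,z)\le C(\Lambda)+C\sum_{k\ge0}\sum_{q\in\mathcal Q_k}1_{3q}(y)1_{3q}(z).
\end{equation}

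Suppose that each cell of side at most $N$ is $K$-good with probability at least $1-\epsilon(\zeta)$. Apply Lemma~\ref{l:scales} with $J=NI_n$ and $n=\lfloor(k-1)/2\rfloor$, and use Lemma~\ref{l:hole}(a) at the separated good scales. This gives a random integer $n_*$ such that, for all problems of size $N$ and shape $\Lambda$,
\begin{equation}\label{e:frostman}
\max_{q\in\mathcal Q_k}\nu(3q)\le2\e^{-k/(10M)}\quad\text{for }k\ge2n_*+2,\qquad \P(n_*>n)\le C(\Lambda,\zeta)2^{-\zeta n}.
\end{equation}

Put $\epsilon_0:=\min\{\epsilon(1),2^{-50}\}$. Let $L=L(N)$ be the least number $L\ge2$ such that each cell of side at most $N$ is $\e^L$-good with probability at least $1-\epsilon_0$. A union bound on the field gives $L\le C\log2N$. When $L$ is large we can therefore choose a power of two $d\ge1$ with $L^{-2}\le d/N<2L^{-2}$.

A rectangle has \emph{length} $\ell$ and \emph{width} $w$ if its terminals have length $w$ and are at distance $\ell$. For integers $w,\ell\in[N/64,5N]$ let
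\[
F_{w,\ell}:=\frac1{(2d+1)^2}\sum_{z\in B(0,d)\cap\Z^2}\log\Con\bigl(z+[0,\ell]\times[0,w]\bigr),
\]
with terminals on the left and right. Let $m(w,\ell)$ be a median of $F_{w,\ell}$.

\begin{lemma}\label{l:conc}
If $L$ is large, then $|F_{w,\ell}-m(w,\ell)|\le C\sqrt L\log L$ with probability at least $1-L^{-50}$.
\end{lemma}

\begin{proof}
The gradient of $F:=F_{w,\ell}$ is $\beta\bar\nu$, where $\bar\nu$ is an average of the measures $\nu$ above. So $\bar\nu$ satisfies \eqref{e:frostman} with $\Lambda=64$, $\zeta=1$ and $M=\e^{C_0L}$. By translation invariance of the gradients of the field, $\E\bar\nu(\{y\})\le(2d+1)^{-2}$ for each vertex $y$. Thus $\E\bar\nu(3q)\le1\wedge CL^44^{-k}$ for $q\in\mathcal Q_k$.

Let $Y$ be $F$ clamped to $[a,b]$, where $a\ge m(w,\ell)$, and put $W_q:=1_{\{F>a\}}\bar\nu(3q)$. Since $0\le\nabla Y\le\beta1_{\{F>a\}}\bar\nu$, \eqref{e:var} and \eqref{e:covcells} give
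\[
\Var Y\le C\,\P(F>a)+C\sum_k\int_0^\infty\e^{-t}\sum_{q\in\mathcal Q_k}\E[W_q\mathsf P_tW_q]\,dt .
\]
We have $\sum_{q\in\mathcal Q_k}W_q\le16\cdot1_{\{F>a\}}$. By \eqref{e:hyper}, the $k$-th term is at most
\[
\frac{C\,\P(F>a)}{1+(k-2\log_2L)_+}.
\]
The terms with $k\le M^2$ therefore sum to at most $CL\,\P(F>a)$. For $k>M^2$ we bound the $k$-th term by $16\,\E\max_q\bar\nu(3q)$ and use \eqref{e:frostman}. These terms sum to at most $CM\e^{-M/10}\le C\e^{-L}$.

On the other hand, $\Var Y\ge\frac12(b-a)^2\P(F\ge b)$. Taking $b-a$ to be a large multiple of $\sqrt L$, we get $\P(F\ge b)\le\frac12\P(F>a)+\e^{-L}$. Iterating $C\log L$ times bounds the upper tail. The lower tail is handled in the same way.
\end{proof}

Conductance increases with the width and decreases with the length. Compare a given rectangle with the translates of a slightly thinner and longer one, and of a slightly wider and shorter one. With $\Delta:=C\sqrt L\log L$ for a suitable $C$, we find that each lattice rectangle $R\subset B(0,10N)$ with width $w$ and length $\ell$ in $[N/32,4N]$ satisfies
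\begin{equation}\label{e:sandwich}
\P\bigl(m(w-2d,\ell+2d)-\Delta\le\log\Con(R)\le m(w+2d,\ell-2d)+\Delta\bigr)\ge1-L^{-40}.
\end{equation}
The Gaussian constant caused by the translation has been absorbed in $\Delta$.

\subsection{Closing the loop}
\begin{lemma}\label{l:L}
We have $\sup_NL(N)<\infty$.
\end{lemma}

\begin{proof}
Assume that $L=L(N)$ is large. Let $q:=[0,N]^2$ and $m^*:=\max_{w\in\cW}m(w+2d,w+8d)$. We show that, with probability tending to one as $L\to\infty$,
\begin{equation}\label{e:loop}
\log\Hard(q)\ge m^*-C\Delta\qquad\text{and}\qquad\log\Easy(q)\le m^*+C\Delta .
\end{equation}
Since $2C\Delta<L$ for large $L$, this forces $L(N)=L(N/2)$ whenever $L(N)$ exceeds a fixed constant, and the lemma follows.

\emph{Hard crossings.} Let $w$ attain $m^*$ and put $w':=w+4d$. By \eqref{e:sandwich}, a rectangle of width $w'$ and length $w'+2d$ has conductance at least $\e^{m^*-\Delta}$ except with probability $L^{-40}$. So does a square of side $w'$. For $0\le i\le3N/(2d)$ take a horizontal crossing of $[2id,2id+w'+2d]\times[0,w']$ and a vertical crossing of $[2id,2id+w']\times[0,w']$. Their union contains a hard crossing of $[0,3N]\times[0,N]$. There are at most $CL^2$ pieces, and the same construction works for each brick of $q$. So (M3) gives the first bound in \eqref{e:loop}.

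\emph{Hooks.} By \eqref{e:hookglue}, (M3), reflection symmetry and the FKG inequality,
\[
\P(\Mod\Gamma_w>4t)^2\le\P(\Con(R_w)>t),
\]
where $R_w$ has width $w$ and length $w+10d$. For $t=\e^{m^*+\Delta}$ the right side is at most $L^{-40}$. At most $CL^6$ hook families meet $3q$. By a union bound and (M1), the paths in $3q$ that contain a hook have modulus at most $\e^{m^*+C\Delta}$ with high probability.

\emph{Paths without hooks.} With probability at least $0.9$, all $2^{40}$ cells of side $2^{-12}N$ in $B(0,128N)$ are $\e^L$-good. By (B4), all the variables $F_{w,\ell}$ are then within $CL$ of each other. By Lemma~\ref{l:conc}, so are all the medians $m(w,\ell)$. Hence, by \eqref{e:sandwich}, with high probability $\Easy(q')\le\e^{m^*+CL}$ for all cells $q'\subset3q$ of side $N/16$.

Let $\rho$ be the sum of the optimal edge lengths for the easy crossings of the bricks of these cells. Then $\sum_ec_e\rho_e^2\le C\e^{m^*+CL}$. By (B1), each path in $3q$ of diameter at least $N/4$ has $\rho$-length at least one. By Lemma~\ref{l:crooked}, an easy crossing of a brick of $q$ that contains no hook has $\rho$-length at least $2^{cL^2}$. These crossings thus have modulus at most $C4^{-cL^2}\e^{m^*+CL}\le\e^{m^*}$. This proves the second bound in \eqref{e:loop}.
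\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:moments}]
Replacing $N$ by a comparable power of two changes the field by a centered Gaussian constant of bounded variance, and changes the shape by a bounded factor. So we may use the estimates above. By \eqref{e:covcells} and \eqref{e:frostman}, $F:=\log\Con$ satisfies
\begin{equation}\label{e:grad}
\langle\nabla F,\Sigma\nabla F\rangle\le Cn_*+C(\Lambda,K),
\end{equation}
where the first constant depends only on $\gamma$. Lemma~\ref{l:L} allows $\zeta=1$ with a fixed $K$. So $\Var F$ is bounded, by \eqref{e:var}. In particular $\log(\Easy(q)/\Hard(q))$ has bounded variance, and its median is bounded above. It follows that
\begin{equation}\label{e:Kgood}
\lim_{K\to\infty}\inf_q\P(q\text{ is $K$-good})=1 .
\end{equation}
Every $\zeta$ is now allowed in \eqref{e:frostman}, so \eqref{e:grad} and \eqref{e:pisier} bound all exponential moments of $F-\E F$. By \eqref{e:Kgood} and (B4), the means $\E F$ for any two problems of size $N$ and shape $\Lambda$ differ by at most $C(\Lambda)$. This gives the moment bounds and the claim about $a_{N'}/a_N$.

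For the last claim let $N$ be an integer. The left-right conductance of $[0,N+1]\times[0,N]$ is the reciprocal of the top-bottom conductance of the dual rectangle with reciprocal edge conductances. After a shift by $(\frac12,\frac12)$, these edge conductances agree with those defined by $-\eta$ up to a factor $\exp(C\max|\nabla\eta|)$, where the maximum is over $B(0,3N)$. Take expected logarithms. Since $-\eta$ has the law of $\eta$ and $\E\max|\nabla\eta|\le C\sqrt{\log2N}$, we get $|2\log a_N|\le C\sqrt{\log2N}$.
\end{proof}

\subsection{Regularity of harmonic functions}\label{ss:reg}
We return to the lattice $N^{-1}\Z^2$.

\begin{lemma}\label{l:reg}
There are $\alpha>0$ and, for each $\Lambda$, random radii $r_N(\Lambda)>0$ with $1/r_N(\Lambda)$ tight, such that the following hold for $x\in B(0,\Lambda)$ and $N^{-1}\le r\le r_N(\Lambda)$. Write $B:=B(x,r)$ and $B':=B(x,r^{1/3})$.
\begin{enumerate}
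\item[(a)] If $u$ is harmonic in $B'$, then $\osc_Bu\le r^\alpha\osc_{B'}u$. If also $u\ge0$, then $\max_Bu\le C\min_Bu$.
\item[(b)] Given a path from $B$ to the complement of $B'$, the walk started in $B$ hits it before leaving $B'$ with probability at least $1-r^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:Kgood} and Lemma~\ref{l:scales}, there are a fixed $K$ and radii $r_N(\Lambda)$ as stated such that each $x$ has at least $c\log(1/r)$ separated scales $s\in[r,r^{1/3}/32]$ with a $K$-good collar. At each of them, Lemma~\ref{l:hole}(b) and the maximum principle give a Harnack inequality from $B(x,16s)$ to $B(x,s)$, and hence a contraction of oscillations. This proves (a).

For (b), let $w$ be the probability of leaving $B'$ before hitting the path. It is subharmonic in $B'$ and vanishes on the path. Apply Lemma~\ref{l:hole}(b) to $\max_{B(x,16s)}w-w$. The circuit meets the path, so $\max_{B(x,s)}w\le(1-\e^{-M})\max_{B(x,16s)}w$. Now iterate.
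\end{proof}

\section{Subsequential limits}\label{s:limits}

\subsection{Energy forms}
\begin{definition}\label{d:form}
An \emph{energy form} is a lower semicontinuous map $\cE\colon\cC\to[0,\infty]$ with the following properties. Its domain $\cF:=\{\cE<\infty\}$ is a dense subalgebra containing the constants, $\cE$ is quadratic on $\cF$, and $\cE(\phi\circ f)\le\cE(f)$ for $1$-Lipschitz $\phi$. There are finite signed measures $\mu_{f,g}$ on $\R^2$, symmetric and bilinear in $f,g\in\cF$, such that $\mu_f:=\mu_{f,f}$ is nonnegative, has mass $\cE(f)$ and vanishes on open sets where $f$ is constant, and such that
\begin{equation}\label{e:leibniz}
\cE(f,g\varphi)=\mu_{f,g}(\varphi)+\mu_{f,\varphi}(g),\qquad f,g,\varphi\in\cF.
\end{equation}
We call $u\in\cF$ \emph{harmonic} in an open set $U$ if $\cE(u,v)=0$ for all $v\in\cF$ with compact support in $U$.
\end{definition}

The lattice forms $\cE_N$ have all these properties, except that $\mu_f$ is only guaranteed to vanish at points within distance $1/N$ of which $f$ is constant.

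\begin{lemma}\label{l:calc}
Let $\cE$ be an energy form and let $f,g\in\cF$.
\begin{enumerate}
\item[(a)] If $f_n\to f$ uniformly and $\limsup\cE(f_n)\le\cE(f)$, then $\cE(f_n-f)\to0$.
\item[(b)] We have $\mu_f=\mu_g$ on open sets where $f=g$. A function in $\cC$ that agrees near each point with a member of $\cF$ belongs to $\cF$.
\item[(c)] $\mu_{f\vee g}+\mu_{f\wedge g}=\mu_f+\mu_g$.
\item[(d)] $\cE(fg)^{1/2}\le\mu_f(g^2)^{1/2}+\mu_g(f^2)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the parallelogram law and lower semicontinuity at $2f$. For (b), use the Cauchy--Schwarz inequality for $\mu$ and a partition of unity in $\cF$. Part (d) follows from \eqref{e:leibniz} for $\cE(fg,fg)$ and Cauchy--Schwarz. For (c), put $w:=f-g$. By (a), $(w-\delta)_+\to w_+$ in energy as $\delta\downarrow0$. The measures of $(w-\delta)_+$ and $w_-$ have disjoint supports, so $\mu_{w_+,w_-}=0$ and $\mu_{|w|}=\mu_w$. Both sides of (c) thus equal $\frac12(\mu_{f+g}+\mu_w)$.
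\end{proof}

\subsection{Convergence of forms}
Let $\cE_n$ be energy forms, or lattice forms with mesh tending to zero, and let $\mu^n$ be their energy measures. Write $g_n\rightharpoonup g$ if $g_n\to g$ uniformly and $\sup_n\cE_n(g_n)<\infty$. Recall that $\cE_n$ \emph{$\Gamma$-converges} to $\cE$ if $\liminf\cE_n(f_n)\ge\cE(f)$ whenever $f_n\to f$ uniformly, and each $f$ has a \emph{recovery sequence} $f_n\to f$ with $\cE_n(f_n)\to\cE(f)$.

Compose $f_n$ with maps that tend to the identity and have Lipschitz constants tending to one. In this way, for finitely many values $t$, we can arrange that a recovery sequence equals $t$ on $\{f=t\}$. We do so whenever it is convenient.

\begin{lemma}\label{l:gamma}
\textup{(a)} If $\cp_{\cE_n}(\bA)$ has a finite limit for each condenser with rational corners, then $\cE_n$ $\Gamma$-converges, and the $\Gamma$-limit is determined by these limits.

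\textup{(b)} If $\cE_n$ $\Gamma$-converges to $\cE$ and $\cE$ has dense domain, then $\cE$ is an energy form. If $g_n\rightharpoonup f$ and $0\le\varphi\in\cC$, then $\liminf\mu^n_{g_n}(\varphi)\ge\mu_f(\varphi)$. We have $\mu^n_{g_n}(\varphi)\to\mu_f(\varphi)$ if $g_n$ is a recovery sequence, or if all $g_n$ are harmonic in an open set in which $\varphi$ has compact support.
\end{lemma}

\begin{proof}
(a) Fix $\delta\in(0,\frac14)$ and $f\in\cC$, which we may take to vanish at infinity. For each integer $j$ such that $[j\delta,(j+1)\delta]$ lies in the range of $f$, choose a rational condenser $\bA^j$ with
\begin{gather*}
\{f\le j\delta+\delta^2/2\}\subset A^j_0\subset\{f\le j\delta+\delta^2\},\\
\{f\ge(j+1)\delta-\delta^2/2\}\subset A_1^j\subset\{f\ge(j+1)\delta-\delta^2\}.
\end{gather*}
The gaps have disjoint closures. Let $v_j$ take values in $[0,1]$ and equal $i$ on $A_i^j$. With a suitable additive constant, the \emph{staircase} $\delta\sum_jv_j$ is within $\delta$ of $f$. For large $n$ its energy is $\delta^2\sum_j\cE_n(v_j)$.

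Conversely, let $\|g-f\|_\infty\le\delta^2$, and let $g_j$ be $g$ clamped to $[j\delta+2\delta^2,(j+1)\delta-2\delta^2]$. By the contraction property and locality, for large $n$,
\[
\cE_n(g)\ge\sum_j\cE_n(g_j)\ge(1-4\delta)^2\delta^2\sum_j\cp_{\cE_n}(\bA^j).
\]
Hence the $\Gamma$-limit at $f$ exists and equals $\lim_{\delta\to0}\delta^2\sum_j\lim_n\cp_{\cE_n}(\bA^j)$.

(b) A $\Gamma$-limit of nonnegative quadratic forms is quadratic and lower semicontinuous \cite{DM}. The contraction property is inherited, and it makes $\cF$ an algebra. Let $f_n$ be a recovery sequence for $f\in\cF$. Expanding $\liminf\cE_n(f_n+tg_n)\ge\cE(f+tg)$ for small $t$ of either sign shows that
\begin{equation}\label{e:bilinear}
\cE_n(f_n,g_n)\to\cE(f,g)\qquad\text{whenever }g_n\rightharpoonup g .
\end{equation}
In particular, recovery sequences form a linear space. Let $\varphi_n$ be one for $\varphi\in\cF$. By \eqref{e:leibniz} and \eqref{e:bilinear},
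\begin{equation}\label{e:mudef}
\mu^n_{f_n}(\varphi_n)=\cE_n(f_n,f_n\varphi_n)-\tfrac12\cE_n(\varphi_n,f_n^2)\ \longrightarrow\ \cE(f,f\varphi)-\tfrac12\cE(\varphi,f^2).
\end{equation}
As $\cF$ is dense, $\mu^n_{f_n}$ converges weakly on $\R^2\cup\{\infty\}$ to a measure $\mu_f$ that does not depend on the recovery sequence. If $f$ is constant on an open set, we may take $f_n$ constant there. So $\mu_f$ vanishes on that set, and in particular near infinity. Bilinearity and \eqref{e:leibniz} pass to the limit.

Now let $g_n\rightharpoonup f$ and $w_n:=g_n-f_n\rightharpoonup0$. It suffices to treat $\varphi\in\cF$. By \eqref{e:bilinear},
\[
\mu^n_{f_n,w_n}(\varphi_n)=\cE_n(f_n,w_n\varphi_n)-\mu^n_{f_n,\varphi_n}(w_n)\to0 .
\]
Hence $\mu^n_{g_n}(\varphi)=\mu_f(\varphi)+\mu^n_{w_n}(\varphi)+o(1)$. In the harmonic case the last display also holds with $g_n$ in place of $f_n$, because $\cE_n(g_n,w_n\varphi_n)=0$. Subtracting gives $\mu^n_{w_n}(\varphi)\to0$.
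\end{proof}

\subsection{Limits of the rescaled networks}
By Proposition~\ref{p:moments}, Lemma~\ref{l:reg} and Skorokhod's theorem, each sequence $N\to\infty$ has a subsequence admitting a \emph{convergent coupling}. By this we mean that, almost surely, $h_N\to h$, the capacities of all rational condensers converge in $(0,\infty)$, and each $r_N(\Lambda)$, $\Lambda\in\mathbb N$, stays bounded below. We may add countably many further tight variables to such a coupling.

\begin{lemma}\label{l:dirichlet}
In a convergent coupling, the following hold almost surely. The forms $\cE_N$ $\Gamma$-converge to an energy form $\cE$ that vanishes only on constants. The capacities and voltages of all condensers converge to those of $\cE$.

Further, let $V_N\to V$ be bounded open rectangles and let $f_N$ be a recovery sequence for $f\in\cF$. The function that is $\cE_N$-harmonic in $V_N$ and equals $f_N$ at the other vertices converges uniformly to the unique $u\in\cF$ that is harmonic in $V$ and equals $f$ off $V$.
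\end{lemma}

\begin{proof}
The voltages and the harmonic extensions are equicontinuous, by Lemma~\ref{l:reg}(a) in the interior and Lemma~\ref{l:reg}(b) near the boundary. Their energies are bounded, so their subsequential limits lie in the domain $\cF$ of the $\Gamma$-limit. Staircases then show that $\cF$ is dense, and Lemma~\ref{l:gamma}(b) applies.

Let $u$ be a subsequential limit of the voltages of $\bA$. For every $f$ with $f=i$ on $A_i$,
\[
\cE(u)\le\liminf\cp_{\cE_N}(\bA)\le\limsup\cp_{\cE_N}(\bA)\le\cE(f)
\]
along that subsequence. So the capacities converge and $u$ is a minimizer. A nonconstant function, after clamping and an affine change, is admissible for some rational condenser. It therefore has positive energy.

By \eqref{e:bilinear}, limits of harmonic functions are harmonic. The difference $w$ of two solutions of one of our Dirichlet problems vanishes outside the domain. By Lemma~\ref{l:calc}(a) it is the limit in energy of the compactly supported functions $(w-\delta)_+-(w+\delta)_-$. Hence $\cE(w)=0$ and $w=0$.
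\end{proof}

We record three consequences. Voltages of $\cE$ obey the maximum principle in the gap, being limits of lattice voltages. The measure $\mu_u$ of a voltage is carried by the open gap, because $u$ clamped to $[\theta,1-\theta]$ tends to $u$ in energy as $\theta\downarrow0$. Finally, the proof of Lemma~\ref{l:gamma}(a) for a constant sequence and Lemma~\ref{l:calc}(a) show that
\begin{equation}\label{e:stairs}
\text{each $f\in\cF$ is a limit, uniformly and in energy, of staircases made of voltages.}
\end{equation}

\begin{lemma}\label{l:meas}
In a convergent coupling, the limiting capacity of a condenser is measurable with respect to the restriction of $h$ to any neighborhood of the closure of its gap.
\end{lemma}

\begin{proof}
Let $F_N:=\log\cp_{\cE_N}(\bA)$, with gradient $\beta\nu$. By \eqref{e:frostman}, $\E\max_x\nu(B(x,r))\le Cr^c$ for $r\ge1/N$. Let $Y_N$ be the vector of the means of $h_N$ over the cells of side $s$ within distance $s$ of the gap. Let $\nu'$ be obtained from $\nu$ by spreading its mass uniformly within each of these cells. For fixed $\nu'$, the pairing of $h_N$ with $\nu'$ is a function of $Y_N$. So \eqref{e:var} for the conditional law gives
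\[
\E\Var(F_N\mid Y_N)\le\beta^2\,\E\langle\nu-\nu',\Sigma(\nu-\nu')\rangle .
\]
As $\nu-\nu'$ has mass zero, we may replace $\Sigma(x,y)$ by $-\mathfrak a(N(x-y))$ plus any constant. For fixed $\delta>0$ this kernel equals $-\frac2\pi\log(\|x-y\|_2\vee\delta)$ up to an error of at most
\[
C\Bigl(1+\log\frac\delta{|x-y|\vee N^{-1}}\Bigr)1_{\{|x-y|\le\delta\}}+o(1).
\]
The truncated kernel is $C/\delta$-Lipschitz and contributes at most $Cs/\delta$. The bound on $\nu(B(x,r))$ also holds for $\nu'$, so the error contributes at most $C\delta^c+o(1)$. Thus the expected conditional variance vanishes as $N\to\infty$ and then $s\to0$.

The functions $y\mapsto\E(F_N\mid Y_N=y)$ are Lipschitz uniformly in large $N$. Indeed, $F_N$ is $\beta$-Lipschitz in the supremum norm of the field near the gap, the covariances of the field there with $Y_N$ are bounded, and the covariance matrix of $Y_N$ has an invertible limit. By the Arzel\`a--Ascoli theorem, $\lim F_N$ is within $o(1)$ in $L^2$, as $s\to0$, of a function of the corresponding means of $h$.
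\end{proof}

Each subsequential limit is thus a measurable map $h\mapsto\cE_h$, which we choose so that $\cE_{h+t}=\e^{\beta t}\cE_h$. Let $\fL$ be the set of these maps, modulo null sets. By Proposition~\ref{p:moments} and the definition of $a_N$,
\begin{equation}\label{e:norm}
\E\log\cp_{\cE}\bigl(\{|x|\ge2\},\{|x|\le1\}\bigr)=0\qquad\text{for all }\cE\in\fL .
\end{equation}
For $r>0$ define the rescaled form by $\cE^{(r)}_{h(r\cdot)}(f(r\,\cdot)):=\cE_h(f)$. This makes sense because similarities map the law of $h$ to an equivalent law.

\begin{proposition}\label{p:axioms}
Each $\cE\in\fL$ has the following properties.
\begin{enumerate}
\item[(L1)] It satisfies Theorem~\ref{t:network}\textup{(i)}.
\item[(L2)] It satisfies Theorem~\ref{t:network}\textup{(ii)}.
\item[(L3)] It satisfies Theorem~\ref{t:network}\textup{(iii)} for translations and for the symmetries of the square.
\item[(L4)] For each $r>0$ there is a unique $c_r\in(0,\infty)$ with $\cE^{(r)}/c_r\in\fL$.
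\end{enumerate}
Moreover, each sequence in $\fL$ has a subsequence that a.s.\ $\Gamma$-converges to a member of $\fL$.
\end{proposition}

\begin{proof}
Property (L1) follows from Lemma~\ref{l:meas} and the formula in the proof of Lemma~\ref{l:gamma}(a). The lattice form for the field $h_N+\varphi$ equals $(1+o(1))\mu^N_f(\e^{\beta\varphi})$, uniformly in $f$. By Lemma~\ref{l:gamma}(b), its $\Gamma$-limit has the same recovery sequences as $\cE_h$ and has energy measures $\e^{\beta\varphi}\mu_f$. By Lemma~\ref{l:contig}, applied to rational capacities, this limit is $\cE_{h+\varphi}$. This proves (L2), and (L3) follows in the same way from the symmetries of the lattice.

For (L4), note that the dilation turns $a_N\cE_N$ into $a_{rN}\cE_{rN}$ evaluated in the field $h_N(r\,\cdot)$. Pass to a subsequence along which $\cE_{rN}$ and $a_{rN}/a_N$ converge, and use Lemma~\ref{l:contig}. This gives (L4) with $c_r=\lim a_{rN}/a_N$. Uniqueness follows from \eqref{e:norm}.

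Finally, the set of subsequential limits of a tight family of laws is compact. So any sequence in $\fL$ has a subsequence along which the rational capacities converge in law, jointly with $h$, to those of some $\cE\in\fL$. Since the limit is a function of $h$, the convergence holds in probability, and a.s.\ along a further subsequence. Now apply Lemma~\ref{l:gamma}(a).
\end{proof}

For $\cE\in\fL$ and a cell $q$ of side $r$, put $\lambda(q):=c_r\e^{\beta h(q)}$. A \emph{cutoff} for $q$ is a function $\chi\in\cC$ with $1_q\le\chi\le1_{3q}$. Call $q$ \emph{$K$-regular} if
\begin{enumerate}
\item[(R1)] $K^{-1}\le\lambda(q')/\lambda(q)\le K$ for the cells $q'$ adjacent to $q$;
\item[(R2)] there is a cutoff for $q$ with $\cE(\chi)\le K\lambda(q)$;
\item[(R3)] each $u\in\cF$ that is harmonic in the interior of $3q$ obeys
\[
|u(y)-u(z)|\le K\bigl(|y-z|/r\bigr)^\alpha\bigl(\mu_u(3q)/\lambda(q)\bigr)^{1/2},\qquad y,z\in q .
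\]
\end{enumerate}
Events that quantify over functions, here and below, are built from projections of Borel sets, so they are measurable for the completed $\sigma$-field. In (R3) we may cut $u$ off outside $4q$. By (L1) and \eqref{e:mudef}, regularity is thus determined by $h$ in $5q$ modulo constants. The same applies to the events attached to cells in Section~\ref{s:unique}.

\begin{lemma}\label{l:regular}
As $K\to\infty$, we have $\P(q\text{ is $K$-regular})\to1$, uniformly in $q$ and in $\cE\in\fL$.
\end{lemma}

\begin{proof}
By (L3) and (L4) we may take $q=[0,1]^2$. Then (R1) is clear, and (R2) follows from Proposition~\ref{p:moments}. By Lemma~\ref{l:dirichlet}, a function $u$ as in (R3) is the uniform limit of functions $u_N$ of bounded energy that are $\cE_N$-harmonic in the interior of $\frac52q$. By Lemma~\ref{l:gamma}(b), $\limsup\mu^N_{u_N}(2q)\le\mu_u(3q)$.

Apply (M2) to the lengthwise crossings of the four rectangles that make up the annulus between $\frac32q$ and $\partial(2q)$. With Proposition~\ref{p:moments} and the maximum principle, this gives $\osc_{\frac32q}u_N\le K_N\,\mu^N_{u_N}(2q)^{1/2}$, where the $K_N$ are tight and do not depend on $u$. Lemma~\ref{l:reg}(a) now yields (R3) in the limit, with a constant whose tail is bounded uniformly over $\fL$.
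\end{proof}

\section{Uniqueness of the limit}\label{s:unique}

Put $\epsilon:=\epsilon(1)/2$. Fix $K$ so that cells are $K$-regular with probability at least $1-\epsilon$ for all members of $\fL$, and call such cells \emph{regular}. Fix $\cE\in\fL$. Constants in this section may depend on $K$. We say that an event attached to cells is \emph{frequent} if, for infinitely many $n$, it has probability at least $1-\epsilon$ at half or more of the scales in $I_n$.

\subsection{Selecting a scale}
\begin{lemma}\label{l:select}
Let $G_q$ be frequent and determined by $h$ in $5q$ modulo constants. Almost surely, for each bounded set there are arbitrarily large $n$ with the following property. Whenever $x$ lies in the set and $\nu\ne0$ is a finite measure with $\nu(B(x,4^{-n}))\ge2^{-5n}\nu(\R^2)$, there is $r\in I_n$ such that all cells in the collar of $x$ at scale $r$ are regular and satisfy $G_q$, and
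\begin{equation}\label{e:doubling}
\nu(B(x,16r))\le2^{100}\nu(B(x,r)).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:scales} and the Borel--Cantelli lemma, for infinitely many $n$ each $x$ in the set has at least $0.45n$ scales in $I_n$ with the required collar. The product of $\nu(B(x,16r))/\nu(B(x,r))$ over $r\in I_n$ telescopes and is at most $2^{20n}$. So \eqref{e:doubling} fails for at most $n/5$ scales.
\end{proof}

Suppose that the collar of $x$ at scale $r$ is regular. By (R1), the numbers $\lambda(q)$ in it are comparable to a single number $\lambda$. If $u$ is a voltage and $B(x,16r)$ lies in the gap, then the maximum principle and (R3) give
\begin{equation}\label{e:osc}
\osc_{S_6}u\le\sum_{q\text{ in ring }6}\osc_qu\le C\bigl(\mu_u(B(x,16r))/\lambda\bigr)^{1/2}.
\end{equation}
Given cutoffs for the cells of the fourth ring, take their maximum and change it to $1$ on $S_4$. We call the result a \emph{plateau}. It vanishes off $S_5$. By Lemma~\ref{l:calc}(b,c), its energy is at most the sum of the energies of the cutoffs.

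\subsection{Comparison up to constants}
In the next lemma, $\cD$ is an energy form satisfying (L1)--(L3), or else a linear combination of $\cE$ and such a form $\cE'$. In the second case we assume that $\cE'$ and $\cD$ are both comparable to $\cE$ and that the energy measures of $\cD$ are nonnegative. Lemma~\ref{l:calc}(b,c) then holds for $\cD$ by linearity. Also $\cD$ is lower semicontinuous, since $f_n\rightharpoonup f$ implies $\cD(f,f_n)\to\cD(f)$ by \eqref{e:bilinear}.

\begin{lemma}\label{l:upper}
There is $C_1=C_1(K)$ such that the following holds. If the event that $q$ has a cutoff with $\cD(\chi)\le\tau\lambda(q)$ is frequent, then a.s.\ $\cD\le C_1\tau\cE$.
\end{lemma}

\begin{proof}
Both forms are additive over the steps of a staircase. By \eqref{e:stairs} and lower semicontinuity, it is enough to bound $\cD(u)$ for a voltage $u$ of $\cE$.

Fix a small $\theta>0$. The set $T:=\{\theta\le u\le1-\theta\}$ is a compact subset of the gap. Let $\nu$ be $\mu_u$ plus $\theta$ times Lebesgue measure on the gap. For suitable large $n$, Lemma~\ref{l:select} assigns a scale in $I_n$ to each $x\in T$. By compactness and Vitali's covering lemma, there are finitely many $x_i\in T$, with scales $r_i$, such that the squares $B(x_i,r_i)$ are disjoint and the open set $O:=\bigcup_i\operatorname{int}B(x_i,4r_i)$ contains $T$.

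Let $\chi_i$ be the plateau at $(x_i,r_i)$ made of the given cutoffs, so that $\cD(\chi_i)\le C\tau\lambda_i$. Let $m_i$ and $M_i$ be the minimum and maximum of $u$ on $S^i:=S_6(x_i,r_i)$. Define
\[
g_i:=m_i+(M_i-m_i)\chi_i,\qquad g(y):=\max\{g_i(y)\colon y\in\operatorname{int}S^i\}\quad(y\in O).
\]
Near each $y\in O$, one of the competing functions equals a constant $M_j\ge u(y)$. If $y\in\partial S^i$, then $g_i=m_i\le u(y)$ near $y$, so the index $i$ does not affect the maximum there. Thus $g$ is locally the maximum of a fixed subfamily of the $g_i$. Also $u\le g\le u+\max_i(M_i-m_i)$, and the last term tends to zero as $n\to\infty$.

Let $\bar g$ and $\bar u$ be $g$ and $u$ clamped to $[2\theta,1-2\theta]$. For large $n$ they agree on $O\setminus T$. So we may extend $\bar g$ by $\bar u$, which is locally constant off $T$. By Lemma~\ref{l:calc}(b,c), \eqref{e:osc} and \eqref{e:doubling},
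\[
\cD(\bar g)\le\sum_i(M_i-m_i)^2\cD(\chi_i)\le C\tau\sum_i\nu(B(x_i,16r_i))\le C_1\tau\,\nu(\R^2).
\]
Let $n\to\infty$ and then $\theta\to0$, and use lower semicontinuity.
\end{proof}

\begin{proposition}\label{p:bilip}
If $\cE,\cE'\in\fL$, then a.s.\ $c_*\cE\le\cE'\le C_*\cE$ for deterministic $c_*,C_*\in(0,\infty)$.
\end{proposition}

\begin{proof}
Let $c'_r$ be the constants of $\cE'$ in (L4), and let $t_n$ be a median of the numbers $c'_r/c_r$, $r\in I_n$. For any $t>\liminf t_n$, (R2) for $\cE'$ and Lemma~\ref{l:upper} give $\cE'\le C_1Kt\,\cE$. Since $\cE'$ vanishes only on constants, $\liminf t_n>0$. Exchanging the two forms gives $\limsup t_n<\infty$. So $\liminf t_n$ and $\liminf1/t_n$ are both finite, and the argument yields both inequalities.
\end{proof}

From now on $c_*$ is the largest and $C_*$ the smallest such constant. On the common domain put
\[
D:=\cE'-c_*\cE,\qquad D_f:=\mu'_f-c_*\mu_f .
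\]
The measures $D_f$ are nonnegative. Indeed, by (L2) and the Cameron--Martin theorem, a.s.\ $D_f(\e^{\beta\varphi})\ge0$ for all $f$ and all $\varphi$ in a countable dense set, hence for all $\varphi\in\cC$. The functions $\e^{\beta\varphi}$ approximate the indicator of any compact set boundedly and pointwise.

\subsection{A zero--one law for the kernel}
The next lemma uses only (L1)--(L3) and the fact that $\cE$ and $\cE'$ are comparable with $D\ge0$. It does not use the optimality of $c_*$.

\begin{lemma}\label{l:kernel}
Suppose that, with positive probability, there are an open square $U$ and a function $f\in\cF$, nonconstant on $U$, with $D_f(U)=0$. Then a.s.\ the unit cell has a cutoff $\chi\in\cF$ with $D(\chi)=0$.
\end{lemma}

\begin{proof}
For an open square $U$, let $\cK(U)$ be the closure in $C(\overline U)$ of the restrictions of the functions $f\in\cF$ with $D_f(U)=0$. It contains the constants. It is a linear space because $f\mapsto D_f(U)$ is a nonnegative quadratic form. It is closed under $\vee$ and $\wedge$ by Lemma~\ref{l:calc}(c).

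By (L2), $\cK(U)$ is a.s.\ unchanged when a smooth $\varphi\in\cC$ is added to $h$. A Gaussian measure is ergodic under shifts by a dense subspace of its Cameron--Martin space. So $\cK(U)$ meets a given open ball with probability zero or one. By separability, $\cK(U)$ is a.s.\ equal to a deterministic space. By (L3), these spaces are covariant under translations and quarter turns. They are also stable under restriction to smaller squares.

By assumption some $\cK(U)$, where $U$ has rational corners, contains a nonconstant function $g$. Choose a mollification $g*\rho$ with small support, and $z\in U$, such that $\nabla(g*\rho)(z)\ne0$. Let $U'$ be a small open square centered at the origin. The closed linear space $\cK(U')$ contains every translate of $g$ that is defined on $\overline{U'}$. Hence it contains $G:=(g*\rho)(z+\cdot)$, and also the rotation of $G$ by a quarter turn. These two smooth functions have linearly independent gradients at the origin. After shrinking $U'$ they separate the points of $\overline{U'}$. By the lattice form of the Stone--Weierstrass theorem, $\cK(U')=C(\overline{U'})$.

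Thus a.s.\ there is $f\in\cF$ with $D_f(U')=0$, $f>1$ on $\frac12U'$ and $f<0$ near $\partial U'$. Clamp $f$ to $[0,1]$ and set it to zero off $U'$. This gives a function in the kernel of $D$ that equals $1$ on $\frac12U'$. The same holds in each translate of $U'$. The maximum of finitely many such functions is the required cutoff.
\end{proof}

We do not yet know that the forms are scale invariant. We therefore need a version of this lemma that is uniform in the scale.

\begin{lemma}\label{l:dichotomy}
Given $\kappa,\tau>0$, there is $m\in\mathbb N$ such that, at each scale $r\in2^\Z$, one of the following events has probability at least $1-\epsilon$ for the cells $q$ of side $r$.
\begin{enumerate}
\item[(I)] If $q$ is regular, then each $u\in\cF$ that is harmonic in the interior of $3q$ and satisfies $\lambda(q)(\osc_qu)^2\ge\kappa\mu_u(3q)$ also satisfies $D_u(3q)\ge\lambda(q)(\osc_qu)^2/m$.
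\item[(II)] There is a cutoff $\chi\in\cF$ for $q$ with $D(\chi)+\cE(\chi)/m\le\tau\lambda(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that for each $m$ both probabilities are below $1-\epsilon$ at some scale $r_m$. Put
\[
\cE^m:=\cE^{(r_m)}/c_{r_m},\qquad\cE'^m:=\cE'^{(r_m)}/c_{r_m},\qquad D^m:=\cE'^m-c_*\cE^m .
\]
Then (I) and (II) each fail with probability more than $\epsilon$ for these forms, with $q=[0,1]^2$ and $\lambda:=\e^{\beta h(q)}$. By \eqref{e:norm} we have $c'_r/c_r\in[c_*,C_*]$. By Proposition~\ref{p:axioms}, along a subsequence $\cE^m$ and $\cE'^m$ a.s.\ $\Gamma$-converge to energy forms $\tilde\cE$ and $\tilde\cE'$. These satisfy (L1)--(L3) and $c_*\tilde\cE\le\tilde\cE'\le C_*\tilde\cE$. Put $\tilde D:=\tilde\cE'-c_*\tilde\cE$.

With probability at least $\epsilon$, (I) fails for infinitely many $m$. On this event, take witnesses $u_m$ normalized by $u_m(0)=0$ and $\osc_qu_m=1$. Then
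\[
\mu^m_{u_m}(3q)\le\lambda/\kappa,\qquad D^m_{u_m}(3q)\le\lambda/m .
\]
By (R3), a subsequence converges uniformly on $q$. The limit is nonconstant on some open square $U$ whose closure lies in the interior of $q$. Multiply $u_m$ by a recovery sequence of functions that equal $1$ on $U$ and are supported in the interior of $q$. By Lemma~\ref{l:calc}(d), we get $g_m\rightharpoonup g$ for both sequences of forms, with $g_m=u_m$ on $U$.

Let $\varphi\ge0$ have compact support in $U$. Since $g_m$ is $\cE^m$-harmonic in $U$, Lemma~\ref{l:gamma}(b) gives $\mu^m_{g_m}(\varphi)\to\tilde\mu_g(\varphi)$. It also gives $\liminf\mu'^m_{g_m}(\varphi)\ge\tilde\mu'_g(\varphi)$. Hence $\tilde D_g(U)=0$.

By Lemma~\ref{l:kernel}, a.s.\ there is a cutoff $\chi$ for $q$ of finite energy with $\tilde D(\chi)=0$. Take a recovery sequence $\chi_m$ for $\cE'^m$ that consists of cutoffs. Then $\cE^m(\chi_m)$ is bounded and
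\[
\limsup D^m(\chi_m)\le\tilde\cE'(\chi)-c_*\tilde\cE(\chi)=0 .
\]
So a.s.\ (II) holds for all large $m$ in the subsequence. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:network}}
\begin{proposition}\label{p:unique}
We have $c_*=C_*$. Consequently $\fL$ has exactly one element.
\end{proposition}

\begin{proof}
We first choose $\kappa$. Let $u$ be a voltage of $\cE$. Suppose that $B':=B(x,16r)$ lies in the gap, that the collar of $x$ at scale $r$ is regular, and that $\nu=\mu_u$ satisfies \eqref{e:doubling}. Let $\chi$ be the plateau given by (R2), and let $w:=u-u(x)$. By \eqref{e:leibniz}, $0=\cE(u,\chi w)=\mu_u(\chi)+\mu_{u,\chi}(w)$. Hence
\[
2^{-100}\mu_u(B')\le\mu_u(\chi)\le C\,(\osc_{S_6}u)\bigl(\lambda\,\mu_u(B')\bigr)^{1/2}.
\]
By the first inequality in \eqref{e:osc}, some cell $q$ of the sixth ring satisfies
\begin{equation}\label{e:kappa}
\lambda(q)(\osc_qu)^2\ge\kappa\,\mu_u(B'),
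\end{equation}
where $\kappa>0$ depends only on $K$.

Suppose that $c_*<C_*$. Apply Lemma~\ref{l:dichotomy} with this $\kappa$ and with $\tau:=(C_*-c_*)/(2C_1)$. At least one of the events (I) and (II) is frequent.

If (II) is frequent, then Lemma~\ref{l:upper} with $\cD=D+\cE/m$ gives $D\le\frac12(C_*-c_*)\cE$. This contradicts the minimality of $C_*$.

Suppose that (I) is frequent, and let $u$ be a voltage. The points $x$ with $\mu_u(B(x,4^{-n}))<2^{-5n}\cE(u)$ have $\mu_u$-measure $O(16^n2^{-5n})$, which is summable. So for $\mu_u$-a.e.\ $x$, Lemma~\ref{l:select} with $\nu=\mu_u$ gives arbitrarily small scales $r$ at which some regular cell satisfies both \eqref{e:kappa} and (I). At these scales
\[
D_u(B(x,16r))\ge(\kappa/m)\,\mu_u(B(x,16r)).
\]
The Besicovitch differentiation theorem yields $D(u)\ge(\kappa/m)\cE(u)$. By \eqref{e:stairs} this extends to all of $\cF$, which contradicts the maximality of $c_*$.

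Thus $\cE'=c_*\cE$, and $c_*=1$ by \eqref{e:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:network}]
The convergence follows from Lemma~\ref{l:dirichlet} and Proposition~\ref{p:unique}. Items (i) and (ii) are (L1) and (L2). By the proof of (L4), every subsequential limit of $a_{rN}/a_N$ equals $c_r$. So $a_N$ is regularly varying. Its index is zero by Proposition~\ref{p:moments}. Hence $c_r=1$ and $\cE^{(r)}=\cE$.

It remains to treat a rotation $\Phi$. The form $\cE'_h(f):=\cE_{h\circ\Phi}(f\circ\Phi)$ is scale invariant and satisfies (L1)--(L3). Its domain is dense, so for large $\tau$ Lemma~\ref{l:upper} applies and gives $\cE'\le C\cE$. The same bound for $\Phi^{-1}$ gives $\cE\le C\cE'$. Beyond (L1)--(L3) and comparability, the proofs of Lemma~\ref{l:dichotomy} and of $c_*=C_*$ use only the compactness of the rescalings of $\cE'$, which is now trivial. So $\cE'=c_*\cE$. The expected logarithm of the capacity of a round annulus about the center of $\Phi$ is finite and is the same for both forms. Therefore $c_*=1$.
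\end{proof}

\section{Convergence of the random walk}\label{s:walk}

It suffices to prove almost sure convergence in convergent couplings, to limits that are functions of $h$ and do not depend on the subsequence. Unless stated otherwise the walk lives on $N^{-1}\Z^2$. We write $\tau_V$ for the number of steps it takes to leave $V$.

\subsection{The path}
Fix a bounded open rectangle $U$ and $\delta>0$. For $x\in U$ let $V(x):=U\cap\operatorname{int}B(x,\delta)$. The \emph{skeleton} $Y_0,Y_1,\dots$ starts where the walk does. If $Y_i\in U$, then $Y_{i+1}$ is the point at which the walk next leaves $V(Y_i)$. Otherwise $Y_{i+1}:=Y_i$.

\begin{proof}[Proof of Theorem~\ref{t:path}]
Let $x_N\to x\in\overline U$. If $x\in U$, then by Lemma~\ref{l:dirichlet} and the density of $\cF$, the law of one skeleton step from $x_N$ converges to a law determined by $x$ and $\cE_h$. If $x\in\partial U$, then by Lemma~\ref{l:reg}(b) it converges to the point mass at $x$, and the step ends outside $U$ with probability tending to one. As this holds for every convergent sequence of starting points, the finite-dimensional distributions of the skeleton converge.

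If $x\in U$, the probability of leaving $V(x_N)$ through its right side is bounded below. Indeed, as a function of the starting point it is harmonic, and by Lemma~\ref{l:reg}(b) it is close to one near the middle of that side. So we can chain the Harnack inequality of Lemma~\ref{l:reg}(a). By compactness of $\overline U$, for large $N$ each step has a uniformly positive chance of leaving $U$ or of moving at least $\delta$ to the right. The number of steps needed to leave $U$ is therefore tight, and the polygon through the skeleton converges in law.

This polygon is within $2\delta+2/N$ of the path of the walk. As $\delta$ is arbitrary, the laws of the paths form a Cauchy sequence in the Prokhorov metric. The space of curves is complete and separable \cite{AB}, so they converge. The limit is determined by the limiting skeletons, and hence by $\cE_h$.
\end{proof}

\subsection{The reversible measure and mean exit times}
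From now on $\gamma<\gamma_{\rm c}$. Let $\fm_N$ give the vertex $x$ the mass $N^{-\psi}\sum_{y\sim x}\e^{\gamma(h_N(x)+h_N(y))}$.

\begin{lemma}\label{l:gmc}
We have $(h_N,\fm_N)\to(h,\fm)$ in law for the vague topology, where $\fm$ is a deterministic positive multiple of the Liouville measure in Theorem~\ref{t:walk}.
\end{lemma}

\begin{proof}
Realize $h_N$, modulo constants, as the orthogonal projection of $h$ onto the piecewise affine functions on the standard triangulation of $N^{-1}\Z^2$, as in \cite{She}. For each of the four lattice directions let $\tilde h_N(x)$ be the average of $h_N$ at $x$ and at its neighbor in that direction.

Shamov's approximation theorem \cite[Section 1.3]{Sha} concerns fields obtained from $h$ by linear maps that converge strongly to the embedding of the Cameron--Martin space into $L^2$. It states that their normalized exponentials converge in probability to the chaos measure of $h$, provided that the covariances converge in measure and the total masses are uniformly integrable. On a bounded set the fields $\tilde h_N$ are of this form, and their covariances converge off the diagonal. Uniform integrability follows from \eqref{e:cov} and Kahane's comparison inequality \cite{Ka}, since $\frac2\pi\beta^2<4$.

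Finally, $\Var\tilde h_N(x)-\frac2\pi\log N$ converges locally uniformly. The limit differs by a constant from the corresponding limit for circle averages. As $\psi=2+\beta^2/\pi$, the claim follows.
\end{proof}

\begin{lemma}\label{l:exit}
There is $\alpha'>0$ such that, for each $\Lambda\ge1$ and some tight variables $\Xi_N$,
\[
E^x\tau_{B(x,s)}\le\Xi_N\,T_N\,s^{\alpha'},\qquad x\in B(0,\Lambda),\quad N^{-1}\le s\le\Lambda .
\]
\end{lemma}

\begin{proof}
We use lattice units. Let $R$ be a power of two. Let $G$ be the potential of a unit current from $x$ to the complement of $B(x,16R)$, where $G=0$. Then $E^x\tau_{B(x,16R)}=\sum_y\pi(y)G(y)$. Put $M(t):=\max_{|y-x|\ge t}G(y)$. Let $H_r(x)$ be the minimum of $\Hard$ over the cells of side $r$ in $B(x,40r)$.

Fix a power of two $r\le R$, and write $a:=M(32r)$ and $b:=M(16r)$. Clamped to $[a,b]$, the function $G$ has energy at most $b-a$. By the maximum principle, $G\ge b$ along some path from $x$ to distance $16r$. Apply (B2) and (M2) to the fourth ring together with a row of cells that joins it to distance $32r$. The resulting connected set meets that path, so $(b-a)^2\le C(b-a)/H_r(x)$. Within $B(x,16)$ we use that no edge carries a current larger than one. Summing over $r$, we get
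\[
E^x\tau_{B(x,16R)}\le C\exp\Bigl(C\max_{B(x,17)}|\nabla\eta|\Bigr)+C\sum_{r\le R}\frac{\pi(B(x,32r))}{H_r(x)} .
\]
With high probability the first term is $N^{o(1)}$, uniformly in $x\in B(0,\Lambda N)$.

Let $q:=q_r(x)$, so that $B(x,32r)\subset67q$. By \eqref{e:cov}, $\pi(67q)\e^{-\beta\eta(q)}$ has expectation at most $Cr^\psi$. By Proposition~\ref{p:moments}, $\max_{x\in q}a_r\e^{\beta\eta(q)}/H_r(x)$ has bounded moments of all orders. Fix $\theta>0$ and take a union bound over the scales and over the $C(N/r)^2$ cells at each scale. For some tight $\Xi_N$ and all $x$ and $r$,
\[
\frac{\pi(B(x,32r))}{H_r(x)}\le\Xi_N\Bigl(\frac Nr\Bigr)^{2+2\theta}\frac{r^\psi}{a_r}\le C\,\Xi_N\,T_N\Bigl(\frac rN\Bigr)^{\psi-2-3\theta}.
\]
The last step uses the slow variation of $a_N$. Since $\psi>2$, we can make the exponent positive and sum over $r$.
\end{proof}

We add $\fm_N$ and the variables $\Xi_N$ to the convergent coupling.

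\begin{lemma}\label{l:mean}
Almost surely, whenever $V_N\to V$ are bounded open rectangles, $e_N(x):=E^x\tau_{V_N}/T_N$ converges uniformly to a continuous function $e$ that is positive in $V$ and determined by $\cE_h$, $\fm$ and $V$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:exit} the functions $e_N$ are uniformly bounded. On the intersection of $V_N$ with a square of side $s$, they differ from a harmonic function with the same boundary values by $O(s^{\alpha'})$. So they are equicontinuous, by Lemma~\ref{l:reg}. The choice of $T_N$ gives $\cE_N(e_N,v)=\fm_N(v)$ for all $v$ vanishing off $V_N$. In particular their energies are bounded.

By \eqref{e:bilinear}, each subsequential limit $e$ vanishes off $V$ and satisfies $\cE(e,v)=\fm(v)$ for all $v\in\cF$ with compact support in $V$. This determines $e$, as in Lemma~\ref{l:dirichlet}. Since $\fm$ charges every open set, $e$ is positive on some small square. By Lemma~\ref{l:reg}, the walk from any given point of $V$ hits that square before leaving $V_N$ with probability bounded below. So $e>0$ in $V$.
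\end{proof}

\subsection{Tightness and the proof of Theorem~\ref{t:walk}}
\begin{lemma}\label{l:tight}
Each sequence $N\to\infty$ has a subsequence with a convergent coupling in which, almost surely, for all $\Lambda,s>0$,
\begin{equation}\label{e:aldous}
\lim_{t\downarrow0}\,\limsup_N\max_{x\in B(0,\Lambda)}P^x\bigl(\tau_{B(x,s)}\le tT_N\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
We use lattice units. For a cell $q$ of side $r$ let $V$ be the interior of $3q$. Let $G_q$ be the event that $P^y(\tau_V>\theta T_r)\ge\theta$ for all $y\in q$. This event depends only on the gradients of $\eta$ in $5q$. By the Markov property, for integers $k$,
\[
P^y(\tau_V>k)\ge\frac{E^y\tau_V-k}{\max_zE^z\tau_V}.
\]
By Lemma~\ref{l:mean}, the variables $\max_zE^z\tau_V/T_r$ and $T_r/\min_{y\in q}E^y\tau_V$ are tight. So for small $\theta$ we have $\P(G_q)\ge1-\epsilon(1)$ for all cells.

Let $N'$ be the power of two in $[N,2N)$. By Lemma~\ref{l:scales}, for all $n$ above a tight threshold with $4^n\le N'$, each $x\in B(0,\Lambda N)$ has $n/5$ separated good scales in $N'I_n$. Add these thresholds to the coupling. To leave $B(x,16\cdot2^{-n}N)$, the walk from $x$ must cross the fourth rings at these scales one after another. On reaching such a ring, it has conditional probability at least $\theta$ of spending more than $\theta T_r$ steps before it reaches the next one. There is $t_n>0$ such that $\theta T_r\ge t_nT_N$ for all $r\in N'I_n$. So the walk leaves within $t_nT_N$ steps with probability at most $(1-\theta)^{n/5}$. Now let $n\to\infty$.
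\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:walk}]
We first stop the walk on leaving a bounded open rectangle $U$. Let $T_N\Delta_i$ be the number of steps between the skeleton points $Y_i$ and $Y_{i+1}$. Put $\bar e_N(x):=E^x\tau_{V(x)}/T_N$ for $x\in U$ and $\bar e_N:=0$ off $U$. Given the past, $\Delta_i$ has mean $\bar e_N(Y_i)$. By the Markov property and Lemma~\ref{l:exit}, its second moment is at most $C\Xi_N\delta^{\alpha'}\bar e_N(Y_i)$. Doob's inequality gives
\[
E^x\Bigl[\max_i\Delta_i^2+\max_k\Bigl|\sum_{i<k}\bigl(\Delta_i-\bar e_N(Y_i)\bigr)\Bigr|^2\Bigr]\le C\Xi_N\delta^{\alpha'}\,\frac{E^x\tau_U}{T_N}\le C\Xi_N^2\delta^{\alpha'} .
\]
For small $\delta$, the space-time graph of the stopped walk is therefore close in probability to the polygon through the points $(\sum_{i<k}\bar e_N(Y_i),Y_k)$.

By Lemma~\ref{l:mean}, $\bar e_N(x_N)$ converges whenever $x_N$ converges in $\overline U$. For a limit in $\partial U$ this uses $\bar e_N(x)\le E^x\tau_U/T_N$. So the polygons converge in law. As in the proof of Theorem~\ref{t:path}, the graphs converge in law as curves, to a limit determined by $h$. By \eqref{e:aldous} and Aldous' criterion \cite{Al}, the stopped paths are tight in $C([0,\infty),\R^2)$. A stopped continuous path and its lifetime are determined by its graph. Hence the stopped paths and $\tau_U/T_N$ converge jointly in law.

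To remove the stopping, let $U_\Lambda:=(-\Lambda,\Lambda)^2$. The quantity in \eqref{e:aldous} is bounded and every sequence has a subsequence as in Lemma~\ref{l:tight}. So \eqref{e:aldous} also holds for its $\P$-expectation along all $N\to\infty$. Apply this with $\Lambda N$ in place of $N$, and note that $T_N/T_{\Lambda N}\to\Lambda^{-\psi}$. We get, for every $t>0$,
\[
\lim_{\Lambda\to\infty}\,\limsup_N\,\E\max_{x\in B(0,\Lambda/2)}P^x\bigl(\tau_{U_\Lambda}\le tT_N\bigr)=0 .
\]
By Fatou's lemma, a.s.\ the limiting lifetimes tend to infinity in probability along a deterministic sequence of $\Lambda$, locally uniformly in the starting point. Thus, almost surely, $\mathbf P_N^{x_N}$ converges to a law $\mathbf P_h^x$ on $C([0,\infty),\R^2)$ for all $x$ and all $x_N\to x$.

Convergence along all such sequences implies that $x\mapsto\mathbf P^x_h$ is weakly continuous, and that the transition operators, applied to bounded continuous functions, converge locally uniformly. The Markov property therefore passes to the limit, and continuity in $x$ upgrades it to the strong Markov property. Reversibility passes to the limit because $\fm_N\to\fm$. By Lemma~\ref{l:exit}, the limit process leaves each bounded set in finite mean time.
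\end{proof}

\end{document}
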